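\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\def\la{\langle}
\def\ra{\rangle}
\def\ep{\varepsilon}
\def\SS{\mathbb S}
\newcommand\RR{\mathbb R}
\newcommand\EE{\mathbb E}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}
\newcommand\cQ{\mathcal Q}
\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\cV{\mathcal V}
\newcommand\cW{\mathcal W}

\begin{document}
\title[Smoothing effect for very soft potentials]
{Smoothing effect of weak solutions for the spatially homogeneous
Boltzmann equation with very soft potentials}
\author{Claude}
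\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q20, 35B65, 82C40}
\keywords{Boltzmann equation, weak solution, very soft potential,
smoothing effect, Fisher information.}

\begin{abstract}
We study weak solutions of the spatially homogeneous Boltzmann equation with
kinetic factor $|v-v_*|^\gamma$, $-3<\gamma<0$, and angular singularity of
order $2s$. We show that every weak solution with finite moments and finite
entropy dissipation is a Schwartz function for positive time, provided that
$\gamma\ge-2$ or $\gamma+4s>0$. This covers all soft inverse power laws.
When $\gamma+2s\ge0$ the hypothesis on the dissipation is removed. The proof
rests on a Lyapunov functional which is finite for all weak solutions, namely
the entropy lost by convolution with a Gaussian.
\end{abstract}
\maketitle

\section{Introduction}

We are concerned with the Cauchy problem
\begin{equation}\label{eq}
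\partial_tf=Q(f,f),\quad t>0,\ v\in\RR^3,\qquad f(0,v)=f_0(v),
\end{equation}
for the collision operator
\[
Q(g,f)=\int_{\RR^3}\int_{\SS^2}B\,(g'_*f'-g_*f)\,d\sigma\,dv_* .
\]
As usual $f'=f(v')$, $g_*=g(v_*)$ and $g'_*=g(v'_*)$, with
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad
v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
The cross section is
\begin{equation}\label{kernel}
B=|v-v_*|^\gamma b(\cos\theta),\qquad
\lim_{\theta\to0}\theta^{2+2s}b(\cos\theta)\in(0,\infty),\qquad 0<s<1,
\end{equation}
where $\theta$ is the angle between $v-v_*$ and $\sigma$. The function
$b\ge0$ vanishes for $\theta>\pi/2$ and is locally bounded for $\theta>0$.
We consider $-3<\gamma<0$, since $\gamma\ge0$ is settled in \cite{AMUXY}.
The entropy, the Fisher information and the entropy dissipation are
\begin{gather*}
H(f)=\int f\log f\,dv,\qquad I(f)=4\int|\nabla\sqrt f|^2dv,\\
D(f)=\frac14\iiint B\,(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}\,d\sigma dvdv_* .
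\end{gather*}
The following notion of solution goes back to Villani \cite{V}.

\begin{defi}
Let $f_0\ge0$, $f_0\ne0$, have finite mass, energy and entropy. A nonnegative
$f\in C([0,\infty);\cD'(\RR^3))$ with $f(0)=f_0$ is a weak solution of
\eqref{eq} if it conserves mass, momentum and energy, if
$H(f(t))\le H(f_0)$ for all $t$, and if
\[
\int f(t)\varphi\,dv-\int f_0\varphi\,dv=\int_0^t\la Q(f,f),\varphi\ra\,d\tau,
\qquad\varphi\in C_0^\infty(\RR^3).
\]
Here, with $B_n=B\,\mathbf 1_{\theta\ge1/n}\mathbf 1_{|v-v_*|\ge1/n}$,
\[
\la Q(f,f),\varphi\ra=\lim_{n\to\infty}\frac12\iiint
B_nff_*(\varphi'+\varphi'_*-\varphi-\varphi_*)\,d\sigma dvdv_* .
\]
For $\gamma<-2$ we also require $D(f)\in L^1_{\rm loc}([0,\infty))$, so that
this limit exists.
\end{defi}

Fix $0\le T_0<T_1$. We shall use the conditions
\begin{gather}
\sup_{T_0\le t\le T_1}\int(1+|v|)^\ell f(t,v)\,dv<\infty
\quad\text{for all }\ell,\label{mom}\\
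\int_{T_0}^{T_1}D(f(t))\,dt<\infty .\label{diss}
\end{gather}
Weak solutions with both properties exist whenever $f_0$ has finite entropy
and finite moments of all orders \cite{V,CCL}.

\begin{theo}\label{main}
Let $B$ satisfy \eqref{kernel} with $-3<\gamma<0$, and let $f$ be a weak
solution satisfying \eqref{mom}. Assume one of the following.

\noindent{\rm 1)} $\gamma+2s\ge0$.

\noindent{\rm 2)} $\gamma\ge-2$ or $\gamma+4s>0$, and \eqref{diss} holds.

\noindent{\rm 3)} $\gamma+2s>-2$, \eqref{diss} holds, and
$\sqrt{f(T_0)}\in H^\eta$ for some $\eta>-\gamma/2-s$.

\noindent Then $f\in L^\infty([t_0,T_1];\cS(\RR^3))$ for all
$t_0\in(T_0,T_1)$. Moreover $I(f(t))$ is nonincreasing on $(T_0,T_1]$, and
\begin{equation}\label{fisher}
I(f(t))\le C\big(1+(t-T_0)^{-1/s}\big).
\end{equation}
\end{theo}

Alexandre, Morimoto, Ukai, Xu and Yang \cite[Theorem 1.2]{AMUXY} obtained the
Schwartz regularity under \eqref{mom} for $\gamma>\max\{-2s,-1\}$, and under
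\eqref{mom} and \eqref{diss} for $\gamma>-2s$. Part 1) removes their
hypothesis \eqref{diss} and includes the endpoint $\gamma=-2s$. Part 2) enters
the very soft range $\gamma+2s<0$ and contains the inverse power laws
$\gamma+4s=1$.

In the very soft range, Golse, Imbert and Silvestre \cite{GIS} showed that for
$-4s\le\gamma<-2s$ the singular times of a suitable weak solution form a set
of Hausdorff dimension at most $|\gamma+2s|/(2s)$. By part 2), this set is
empty if $\gamma>-4s$ and \eqref{mom} holds. Following the work of Guillen and
Silvestre \cite{GS} on the Landau equation, Imbert, Silvestre and Villani
\cite{ISV} proved that $I$ decreases along smooth solutions, under a condition
on $b$ which always holds for $|\gamma|\le2$. They deduced the global
existence of smooth solutions for bounded, decaying data; see also \cite{V2}.
Li \cite{Li}, who treats the cutoff equation, reached all $\gamma>-3$ in the
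underlying inequality on the sphere. For $\gamma+4s=1$, Dong, Guo and Ji
\cite{DGJ} proved well-posedness and smoothing in a logarithmically corrected
critical Sobolev space. To our knowledge, none of these results gives the
smoothness of an arbitrary weak solution when $\gamma+2s<0$. The uniqueness
criterion of \cite{FG} requires $f\in L^1_tL^p_v$ with $p>3/(3+\gamma)$, which
is not known a priori, so estimates for smooth solutions cannot simply be
transferred.

We work directly on the weak solution, with the functional
\begin{equation}\label{J}
J_\ep(f)=H(f)-H(e^{\ep\Delta}f)=\int_0^\ep I(e^{\tau\Delta}f)\,d\tau .
\end{equation}
The second equality is de Bruijn's identity. The functional is finite for
every weak solution, and $J_\ep(f)/\ep$ increases to $I(f)$ as
$\ep\downarrow0$. Our main observation is that for $\gamma\ge-2$ it is
nonincreasing in time, for each $0<\ep\le1$. For $\gamma<-2$ the same holds up
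to an error which comes from relative velocities of size $\sqrt\ep$. The
passage to $f\otimes f$ in polar coordinates is taken from \cite{GS,ISV}.

Theorem \ref{main} does not cover all $\gamma>-3$. We leave open the case
$\gamma+2s\le-2$, and the case of rough data when $\gamma<-2$ and
$\gamma+4s\le0$. We also do not know whether \eqref{diss} is automatic for
$-2\le\gamma<-2s$.

We put $a=-\gamma\in(0,3)$ and normalize the mass to one by rescaling time.
A \emph{density} is a nonnegative function of mass one with finite entropy and
moments. Constants, including those in $\lesssim$, may depend on $B$ and on
bounds for the entropy and the moments, but not on $\ep\in(0,1]$. We write
$\la v\ra=(1+|v|^2)^{1/2}$ and $\tau_yf=f(\cdot-y)$. A bar denotes the mean
over the azimuthal angle of a collision, and
$d\nu=2\pi b(\cos\theta)\sin\theta\,d\theta$.

Section \ref{s2} contains a coercive estimate for $J_\ep$. Section \ref{s3}
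compares the evolutions of $H(f)$ and $H(e^{\ep\Delta}f)$. In Section \ref{s4}
we show that solutions with some extra integrability are smooth, and Section
\ref{s5} completes the proof of Theorem \ref{main}.

\section{A coercive estimate}\label{s2}

For a function $\Theta(\sigma,\sigma')$ on $\SS^2\times\SS^2$, let
$[\Theta]_\theta$ be the integral in $\sigma$ of its mean over the circle
$\sigma'\cdot\sigma=\cos\theta$, and let $[\Theta]=\int[\Theta]_\theta\,d\nu$.
For $G\ge0$ on $\SS^2$ we write $G'=G(\sigma')$ and define
\begin{align*}
\cD(G)&=\Big[(G-G')\log\frac G{G'}\Big],&
\cH(G)&=\Big[\frac{(G-G')^2}{G+G'}\Big],\\
\cW_\theta(G)&=\big[(\sqrt G-\sqrt{G'})^2\big]_\theta,&
\cV(G)&=\min_{c\in\RR}\int(\sqrt G-c)^2d\sigma,\\
\cN(G)&=\frac14\int\sin^2\theta\,d\nu\int\frac{|\nabla G|^2}Gd\sigma,&
\cG(G)&=\big[(G+G')|L\log G-(L\log G)'|^2\big],
\end{align*}
where $L=\sigma\times\nabla_\sigma$. The functionals $\cD,\cH,\cW_\theta,\cN$
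are convex, homogeneous of degree one and rotation invariant. Hence they
decrease under the heat semigroup $S_t$ of the sphere, which is an average of
rotations. The Legendre polynomials satisfy
$\sup_{\ell\ge1}P_\ell(\cos\theta)<1$ for $0<\theta\le\pi/2$, so
$\cV\le C_\theta\cW_\theta$. Together with elementary pointwise bounds this
gives
\begin{equation}\label{gap}
\cV\lesssim\cW_{\pi/2},\qquad
\cV\lesssim\int\cW_\theta\,d\nu\le\tfrac14\cD,\qquad\cH\le\tfrac12\cD .
\end{equation}
Fix $\theta_0\le1$ such that $b\gtrsim\theta^{-2-2s}$ on $(0,\theta_0]$.

\begin{lemm}\label{sphere}
If $G$ is smooth, positive and even, then
\begin{gather}
\tfrac d{dt}\cD(S_tG)=-\cG(S_tG),\qquad
\tfrac d{dt}\cN(S_tG)\le-11\,\cN(S_tG),\label{flow}\\
\cH(G)\le\cN(G)\le\tfrac14\cG(G),\qquad\cH(G)\le\tfrac19\cG(G),\label{nine}\\
\cN(G)\lesssim\delta^{2s}\cG(G)+\delta^{-2}\cW_\delta(G),
\qquad0<\delta\le\theta_0.\label{super}
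\end{gather}
\end{lemm}

The bound $\cN\le\cG/4$ is the curvature estimate of \cite{ISV}. A great circle
inequality like the last one in \eqref{nine}, with the better constant $28/3$
in place of $9$, is due to Li \cite[Lemma 6.10]{Li}. We prove the form that we
need. Like Li's argument, our proof uses the period $\pi$ and the derivative
transverse to the circle.

\begin{proof}
The Laplacian of the sphere is $\sum L_i^2$, and $L$ generates the rotations,
which preserve $[\,\cdot\,]$ when they act on $\sigma$ and $\sigma'$ together.
The Hessian of $(A-A')\log(A/A')$ is the form $(A+A')(dA/A-dA'/A')^2$. This
gives the identity in \eqref{flow}. The inequality in \eqref{flow} follows
from the Bochner formula and the theorem of Ji \cite{Ji}: for positive even $G$,
\[
\int G\big(|\nabla^2\log G|^2+|\nabla\log G|^2\big)d\sigma
\ge\frac{11}2\int G|\nabla\log G|^2d\sigma .
\]

Fix $\theta$ and put $\varsigma=\sin\theta$. Write $\sigma=\sigma(x)$ and
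$\sigma'=\sigma(x+\theta)$, where $x$ is arc length on a great circle with unit
normal $n$. Then $[\,\cdot\,]_\theta$ is an average, over the circles, of
integrals over the period $x\in[0,\pi]$. We have
$L\log G=p\,n+q\,n\times\sigma$ with $p=(\log G)_x$. Therefore
\[
|L\log G-(L\log G)'|^2=(p-p')^2+q^2+q'^2-2qq'\cos\theta
\ge(p-p')^2+\varsigma^2\max\{q^2,q'^2\}.
\]
By isotropy $[Gq^2]_\theta=[Gp^2]_\theta=\frac12\int|\nabla G|^2/G$. Thus
\begin{equation}\label{circle}
\cG(G)\ge\big[(G+G')(p-p')^2+\varsigma^2(Gp^2+G'p'^2)\big]\ge4\cN(G).
\end{equation}

For \eqref{super} we use
\[
\delta\,p(x)=\log\frac{G(x+\delta)}{G(x)}
+\int_0^\delta\big(p(x)-p(x+\theta)\big)d\theta
\]
and $A\log_+^2(A'/A)\le4(\sqrt{A'}-\sqrt A)^2$. We take the positive part,
square, multiply by $G$ and integrate. The result follows from
\eqref{circle}, because $\int Gp_+^2$ averages to $\frac14\int|\nabla G|^2/G$
and $\delta^{-1}d\theta\lesssim\delta^{2s}d\nu$ on $(0,\delta)$.

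It remains to bound $\cH$, which we do on each circle. Let $g=\sqrt G$,
$w=g-g'$, $\rho=g^2+g'^2$ and $\Psi=(g^2-g'^2)/\sqrt\rho$. Then $\Psi^2$ is the
integrand of $\cH$. The subscript $j$ denotes the coefficient of
$e^{2ijx}/\sqrt\pi$, so that $|w_j|^2=4\sin^2(j\theta)|g_j|^2$. Since
$|\sin j\theta|\le|j|\varsigma$, we have
$\int\Psi^2\le2\int w^2\le2\varsigma^2\int g_x^2$. This gives $\cH\le\cN$.

Write $(g,g')=\sqrt\rho\,(\cos\varphi,\sin\varphi)$ with $0<\varphi<\pi/2$, and set
\[
U=\int\rho\varphi_x^2,\qquad V=\int(\sqrt\rho)_x^2,\qquad
\Pi=-\int\rho\varphi_x=2\int g'g_x=\sum_j4j\sin(2j\theta)|g_j|^2 .
\]
We have $|p-p'|\ge4|\varphi_x|$ and $U+V=2\int g_x^2$. So by \eqref{circle} it
suffices to prove
\[
E:=16U+4\varsigma^2(U+V)\ge9\int\Psi^2 .
\]
Three facts are needed. First, $\Psi=\sqrt\rho\cos2\varphi$ gives
$\int\Psi_x^2\le V+4U$. Second, any $\pi$-periodic function $Z$ satisfies
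$\int|Z_x|^2\ge2|{\rm Im}\int\bar ZZ_x|$. With
$Z=\sqrt\rho\,e^{i\lambda\varphi}$ this reads $V+\lambda^2U\ge2\lambda|\Pi|$
for all $\lambda>0$, so $|\Pi|\le\sqrt{UV}$. Third, $\Psi=\beta w$ with
$1\le\beta\le\sqrt2$, and $(\sqrt2+\beta)/(\sqrt2-\beta)\ge16/3$. Hence
\[
9\Psi^2\le18w^2-48(\Psi-\sqrt2\,w)^2 .
\]

Let $(c_0,c_1,c_2)=(0,1,0)$ if $\varsigma^2\ge0.7$, and
$(c_0,c_1,c_2)=(0.3,0.4,0.5)$ otherwise. Then
\[
E\ge4\varsigma^2c_0(U+V)+4\varsigma^2c_1(V+4U)+16c_2\varsigma\,\Pi .
\]
This is clear in the first case. In the second it follows from
$1.2\varsigma^2V+(16-3.6\varsigma^2)U\ge8\varsigma\sqrt{UV}$. We now expand in
Fourier series and minimize in each $\Psi_j$. The modes with $\sin j\theta=0$
contribute nonnegative terms, and we obtain
\[
E-9\int\Psi^2\ge8\sum_{\sin j\theta\ne0}\Big(\Lambda_j-\frac94\Big)|w_j|^2,
\qquad\Lambda_j=c_0(y+z^2)+4c_2z+\frac{12c_1y}{3+c_1y},
\]
where $y=j^2\varsigma^2$ and $z=j\varsigma\cot j\theta$. We may take $j\ge1$.
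If $\varsigma^2\ge0.7$, then $\Lambda_j\ge8.4/3.7>9/4$.

Let $\varsigma^2<0.7$, so that $\Lambda_j=0.3y+12y/(7.5+y)+0.3z^2+2z$. If
$y\ge4.5$, then $\Lambda_j\ge5.85-10/3>9/4$. If $y<4.5$, we claim that
$z\ge1-0.7y$. For $j=1$ we have $z=\sqrt{1-y}$ and $y<0.7$, so the claim
holds. For $j=2$, with $c=\cos\theta\ge\sqrt{0.3}$,
\[
z-1+0.7y=(1-c)(2.8c^2+0.8c-1)/c\ge0 .
\]
For $j\ge3$ we have $j\sin(3\pi/4j)\ge\sqrt{4.5}$, so $X:=j\theta<3\pi/4$. Thus
$\iota:=\varsigma/\theta\ge0.9$ and $1-\iota\le\theta^2/6\le0.023y$. The
function $(1-X\cot X)/X^2$ is increasing, hence at most $0.605$. As
$y=\iota^2X^2$, we get $z=\iota X\cot X\ge\iota-0.673y$, which proves the
claim. Finally $0.3z^2+2z$ is increasing for $z\ge-10/3$, so
\[
\Lambda_j\ge2.3+y\Big(\frac{12}{7.5+y}+0.147(7.5+y)-2.6225\Big)\ge2.3
\]
by the inequality of arithmetic and geometric means.
\end{proof}

We now return to a density $f$. Put
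\[
X=\frac{v+v_*}{\sqrt2},\qquad R\sigma=\frac{v-v_*}{\sqrt2},\qquad
\zeta=(X,R),\qquad d\zeta=R^2dR\,dX .
\]
Then $F_\zeta(\sigma)=f(v)f(v_*)$ is even in $\sigma$, and
\[
D(f)=\int\alpha(R)\cD(F_\zeta)\,d\zeta,\qquad
\alpha(R)=\tfrac14(\sqrt2R)^{-a}.
\]
Let $\Gamma_\ep$ be the kernel of $e^{\ep\Delta}$, let $f^\ep=\Gamma_\ep*f$,
and let $F^\ep=f^\ep\otimes f^\ep$. Let $M_k$ be the Markov operator on
$\SS^2$ whose kernel is proportional to $e^{k\sigma\cdot\sigma_1}$. Writing the
heat kernel of $\RR^6$ in these coordinates, we find
\begin{equation}\label{mix}
F^\ep_{\zeta'}=\int M_kF_\zeta\;p_\ep(\zeta,\zeta')\,d\zeta,
\qquad\zeta'=(X',r),\quad k=\frac{Rr}{2\ep},
\end{equation}
where $p_\ep$ is a symmetric Markov density.

Let $W_\tau$ be the Brownian motion in $\RR^3$ with generator $\Delta$, and set
\[
r_\tau=|Re_1+W_\tau|,\qquad\cT_\tau=\int_0^\tau r_u^{-2}du .
\]
We write $\EE_R$ for the expectation. Under $p_\ep(\zeta,\zeta')d\zeta'$ the
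variable $r$ has the law of $r_\ep$, and we identify the two. We use the skew
product decomposition of Brownian motion \cite[\S7.15]{IM}. It states that
$r_\tau=R\exp Y_{\cT_\tau}$, where $Y$ is the diffusion with generator
$\cL=\partial_y^2+\partial_y$ started at $0$, that $\cT_\ep$ is a stopping time
for $Y$, and that
\begin{equation}\label{skew}
M_k=\EE_R\big(S_{\cT_\ep}\,\big|\,r_\ep=r\big).
\end{equation}

We measure the regularity and the concentration of $f$ by
\[
\omega(\lambda)=\sup_{|y|\le\lambda}\|\tau_y\sqrt f-\sqrt f\|_{L^2}^2,\qquad
m(\lambda)=\sup_v\int_{|w-v|\le\lambda}f(w)\,dw .
\]
For integers $n\ge1$ we have $\omega(n\lambda)\le n^2\omega(\lambda)$ and
$m(n\lambda)\lesssim n^3m(\lambda)$.

\begin{lemm}\label{mod}
Let $0<\eta<1$. Then
\begin{gather}
\omega(\sqrt\ep)\lesssim J_\ep(f)\lesssim\ep^\eta\|\sqrt f\|_{H^\eta}^2,
\label{Jmod}\\
\int_{R\le\rho}\cW_\theta(F_\zeta)\,d\zeta\lesssim m(\rho)\,\omega(\theta\rho),
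\qquad\rho>0,\quad0<\theta\le\pi/2 .\label{Wmod}
\end{gather}
If $K\ge1$ and $J_{\ep'}(f)\le K\ep'^\eta$ for $\ep\le\ep'\le1$, then
$m(\sqrt\ep)\lesssim K\ep^\eta$.
\end{lemm}

\begin{proof}
Let $g=\sqrt f$. Relative entropy dominates the squared Hellinger distance, so
\[
J_\ep(f)=\iint\Gamma_\ep(y)\,\tau_yf\log\frac{\tau_yf}{f^\ep}\,dvdy
\ge\int\Gamma_\ep(y)\|\tau_yg-\sqrt{f^\ep}\|_{L^2}^2dy .
\]
For $|h|\le\sqrt\ep$, apply the triangle inequality to
$\tau_{y+h}g-\tau_yg$ and average over $|y|\le\sqrt\ep$. This gives the lower
bound in \eqref{Jmod}.

Let $P(v,w)$ be a smooth positive Markov kernel and $c=(Pg)(v)$. Then
$\nabla Pf=\int\nabla_vP\,(g-c)(g+c)\,dw$, and by the Cauchy--Schwarz inequality
\begin{equation}\label{CS}
\frac{|\nabla Pf|^2}{Pf}\le4\int P\,|\nabla_v\log P|^2\,(g(w)-c)^2dw .
\end{equation}
For the heat kernel this yields
\[
I(f^\tau)\lesssim\tau^{-2}\iint\Gamma_\tau(y)\Gamma_\tau(y')|y|^2
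\omega(|y-y'|)\,dydy'\lesssim\tau^{\eta-1}\|g\|_{H^\eta}^2 .
\]
The upper bound follows from \eqref{J}.

By the collisional symmetries, the left side of \eqref{Wmod} is at most
$4\iint f_*\overline{(g-g')^2}$, taken over $|v-v_*|\le\sqrt2\rho$. On this set
$|v-v'|\le\lambda:=\theta\rho$. Comparing $g$ and $g'$ with the values on the
ball of radius $\lambda$ about $v$, we get
\[
(g-g')^2\lesssim O(v)+O(v'),\qquad
O(v)=\lambda^{-3}\int_{|y|\le2\lambda}(\tau_yg-g)^2(v)\,dy .
\]
The change of variables $v\mapsto v'$ has a Jacobian bounded below and does not
increase $|v-v_*|$. Since $\int O\lesssim\omega(\lambda)$, we obtain
\eqref{Wmod}.

For the last assertion, we compare $g$ with its means over balls of radius
$n\rho$:
\[
m(\rho)^{1/2}\le\omega(n\rho)^{1/2}+Cn^{-3/2}m(n\rho)^{1/2}.
\]
Fix $n$ with $Cn^{-3/2}\le1/(2n)$. Then $\mu(\rho)=\rho^{-\eta}m(\rho)^{1/2}$
satisfies $\mu(\rho)\le C\sqrt K+\mu(n\rho)/2$ for $\sqrt\ep\le\rho\le1$, and
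$\mu\le1$ for $\rho\ge1$. Iteration gives $\mu(\sqrt\ep)\lesssim\sqrt K$.
\end{proof}

The dissipation of $J_\ep$ will be bounded below by
\[
\cK_\ep(f)=\int\alpha(R)\,\EE_R\int_0^{\cT_\ep}\cG(S_tF_\zeta)\,dt\,d\zeta .
\]

\begin{prop}\label{coer}
For $\ep,\lambda\in(0,1]$ and $0<\kappa<1$,
\[
J_\ep(f)\le C\lambda^{2s}\cK_\ep(f)
+C_\kappa\,\ep\big(1+\lambda^{-2}\omega(\lambda)^{1-\kappa}\big).
\]
\end{prop}

\begin{proof}
Let $\xi=\nabla\log f^\tau$ with $0<\tau\le\ep$. Then
$L\log F^\tau=\frac12(v-v_*)\times(\xi-\xi_*)$. Expanding the square and
integrating the cross term by parts, we find
\[
\iint f^\tau f^\tau_*|(v-v_*)\times(\xi-\xi_*)|^2dvdv_*
\ge2\lambda_0I(f^\tau)-12 .
\]
Here $\lambda_0$ is the least eigenvalue of the covariance matrix of $f$. It is
bounded below in terms of the entropy and the energy. By \eqref{mix},
\eqref{skew} and convexity,
\begin{equation}\label{IN}
I(f^\tau)\lesssim1+\int\cN(F^\tau_\zeta)\,d\zeta
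\le1+\int\EE_R\,\cN(S_{\cT_\tau}F_\zeta)\,d\zeta .
\end{equation}
Let $\Omega_0=\{R\le1\}$ and $\Omega_j=\{2^{j-1}<R\le2^j\}$ for $j\ge1$. On
$\Omega_j$ we apply \eqref{super} with
\[
\delta=\theta_0\lambda\big(2^{5j}(1+|W_\tau|)^2\big)^{-1/(2s)} .
\]
Then $\delta^{2s}\lesssim\lambda^{2s}\alpha(R)r_\tau^{-2}$ and
$2^j\delta\le\lambda$. For each value of $W_\tau$, \eqref{Wmod} and the moment
bounds give
\[
\int_{\Omega_j}\cW_\delta(S_{\cT_\tau}F_\zeta)\,d\zeta
\le\int_{\Omega_j}\cW_\delta(F_\zeta)\,d\zeta
\lesssim\min\{\omega(\lambda),C_N2^{-jN}\}
\]
for all $N$. We multiply by $\delta^{-2}$, sum in $j$ and take the expectation.
The result is at most $C_\kappa\lambda^{-2}\omega(\lambda)^{1-\kappa}$. It
remains to integrate \eqref{IN} over $\tau\in(0,\ep)$, using
$d\cT_\tau=r_\tau^{-2}d\tau$.
\end{proof}

\section{Mollified entropy and commutator estimate}\label{s3}

For $\varphi\in C^2$, the quantity $\varphi'+\varphi'_*-\varphi-\varphi_*$ is
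bounded by $C\theta|v-v_*|^2\sup|\nabla^2\varphi|$, where the supremum is over
the ball of radius $|v|+|v_*|$. Its azimuthal mean obeys the same bound with
$\theta^2$ in place of $\theta$. Hence, for a density $f$ and every $N$,
\[
|\la Q(f,f),\varphi\ra|\le C_N\sup_v\la v\ra^{-N}|\nabla^2\varphi(v)|
\qquad\text{if }a\le2 .
\]
If $a>2$, the same holds with an extra factor $D(f)^{1/2}$. To see this,
symmetrize in $(v,v_*)\leftrightarrow(v',v'_*)$ and use the Cauchy--Schwarz
inequality.

Thus, for a weak solution satisfying \eqref{mom}, the function $f^\ep(t,v)$ is
absolutely continuous in $t$, and $\partial_tf^\ep$ decays rapidly in $v$,
integrably in time. Moreover $|\log f^\ep|\le C_\ep\la v\ra^2$. The chain rule
and Fubini's theorem give
\begin{equation}\label{chain}
\frac d{dt}H(f^\ep)=-D_\ep(f),\qquad
D_\ep(f):=-\la Q(f,f),\Gamma_\ep*\log f^\ep\ra .
\end{equation}
We now compare $D_\ep(f)$ with $D(f^\ep)$ and with $D(f)$.

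\begin{lemm}\label{Mk}
For even $G\ge0$ and $k>0$,
\begin{gather*}
\cH(M_kG)\lesssim\min\{k^2,k^4\}\cV(G),\\
\cD(M_kG)\lesssim\min\{1,k^4\}\cD(G),\qquad
\cD(M_kG)\lesssim\min\{k,k^4\}\|G\|_{L^1}.
\end{gather*}
\end{lemm}

\begin{proof}
On even functions $M_k$ has a kernel proportional to
$\cosh(k\sigma\cdot\sigma_1)$. Its logarithmic gradient is at most
$\min\{k,k^2\}$. So \eqref{CS} and $\cH\le\cN$ give the first bound.

If $k\le1$, any two values of $M_kG$ are comparable, so
$\cD(M_kG)\lesssim\cH(M_kG)$. The other two bounds then follow from \eqref{gap}
and $\cV(G)\le\|G\|_{L^1}$.

If $k\ge1$, then $\cD(M_kG)\le\cD(G)$ by \eqref{skew}. By convexity we also
have $\cD(M_kG)\le\|G\|_{L^1}\cD(G_k)$, where $G_k$ is the probability density
proportional to $e^{k\sigma\cdot e_1}$. Finally
$\cD(G_k)=2k[G_k(\sigma-\sigma')\cdot e_1]\le2k\int(1-\cos\theta)\,d\nu$.
\end{proof}

Set
\[
q=\Big(\frac rR\Big)^a+\Big(\frac Rr\Big)^a-2,\qquad
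\cE_\ep(f)=\int\alpha(R)\,\EE_R\big(q\,\cD(M_kF_\zeta)\big)d\zeta .
\]
Note that $\alpha(R)q=(\alpha(R)-\alpha(r))^2/\alpha(r)$. We have
\begin{equation}\label{gauss}
\begin{gathered}
\EE_R\,\alpha(r)\sim(R^2+\ep)^{-a/2},\\
\EE_R\big((1+q)k^4\big)\lesssim(R/\sqrt\ep)^{4-a}\quad\text{if }R^2\le\ep,\\
\EE_R\,q\lesssim\ep/R^2,\qquad\EE_R(qk)\lesssim1\quad\text{if }R^2\ge\ep .
\end{gathered}
\end{equation}
Indeed, by scaling we may take $\ep=1$. The bounds then follow from the
Gaussian tail of $r-R$, from $q\lesssim(r-R)^2/R^2$ for $r$ near $R$, and from
the local integrability of $|x|^{-a}$ in $\RR^3$. With Lemma \ref{Mk} we deduce
\begin{align}
\cE_\ep(f)&\lesssim\int\alpha(R)\min\{1,\ep/R^2\}\cD(F_\zeta)\,d\zeta,
\label{E1}\\
\cE_\ep(f)&\lesssim\iint f^\ep f^\ep_*|v-v_*|^{-a}dvdv_*
\qquad\text{if }a\le2 .\label{E2}
\end{align}
By \eqref{mix} and convexity,
\begin{equation}\label{E3}
D(f^\ep)\le\int\EE_R\big(\alpha(r)\cD(M_kF_\zeta)\big)d\zeta
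\le\int\EE_R\big(\alpha(r)\big)\cD(F_\zeta)\,d\zeta\lesssim D(f).
\end{equation}
The first integral in \eqref{E3} is finite for every density, by the last bound
of Lemma \ref{Mk}. Define the $C^2$ function
\[
\chi(y)=\cosh y-1\quad(y\ge0),\qquad\chi(y)=e^{-y}-1+y\quad(y\le0).
\]

\begin{lemm}\label{rep}
If $a\le2$ or $D(f)<\infty$, then
\begin{gather}
|D_\ep(f)-D(f^\ep)|^2\le D(f^\ep)\,\cE_\ep(f),\label{lower}\\
D_\ep(f)\le\int\alpha(R)\,\EE_R\Big(\cD(M_kF_\zeta)
+\chi\big(a\log\tfrac rR\big)\cH(M_kF_\zeta)\Big)d\zeta .\label{upper}
\end{gather}
\end{lemm}

\begin{proof}
Let $A=M_kF_\zeta$ and
$u=\log F^\ep_{\zeta'}(\sigma)-\log F^\ep_{\zeta'}(\sigma')$. We claim that
\begin{equation}\label{form}
D_\ep(f)=\iint\alpha(R)\,[(A-A')u]\,p_\ep\,d\zeta d\zeta' .
\end{equation}
For $\varphi=\Gamma_\ep*\log f^\ep$ we have
$\Phi:=\varphi+\varphi_*=e^{\ep\Delta}\log F^\ep$. With $B_n$ in place of $B$,
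the left side of \eqref{form} is the corresponding truncation of
$\int\alpha\,[(F_\zeta-F_\zeta')(\Phi_\zeta-\Phi_\zeta')]\,d\zeta$. We expand
$\Phi$ as in \eqref{mix}. The operator $M_k$ is symmetric for the bilinear form
$[(G_1-G_1')(G_2-G_2')]_\theta$, since both are diagonal in spherical
harmonics. This gives \eqref{form} for $B_n$.

The logarithmic mean $\ell(A,A')=(A-A')/\log(A/A')$ is concave and homogeneous
of degree one. By \eqref{mix},
\[
\iint\alpha(r)[\ell(A,A')u^2]\,p_\ep\,d\zeta d\zeta'\le D(f^\ep).
\]
So for any weight $\psi(R,r)$ the Cauchy--Schwarz inequality gives
\[
\Big(\iint|\psi|\,\big[|(A-A')u|\big]p_\ep\,d\zeta d\zeta'\Big)^2
\le D(f^\ep)\int\EE_R\Big(\frac{\psi^2}{\alpha(r)}\cD(A)\Big)d\zeta .
\]
The right side is finite for $\psi=\alpha(r)$ and for
$\psi=\alpha(R)-\alpha(r)$. Hence \eqref{form} converges absolutely, and we may
let $n\to\infty$. If $\alpha(R)$ is replaced by $\alpha(r)$, the right side of
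\eqref{form} becomes $D(f^\ep)$. This proves \eqref{lower}.

For \eqref{upper} we use the following inequality, valid for $A,A',z>0$ and
$u\in\RR$:
\begin{multline}\label{point}
z(A-A')u\le z(A-A')\log\frac A{A'}+z\chi(\log z)\frac{(A-A')^2}{A+A'}\\
+\big(Ae^{-u}+A'e^u-A-A'\big).
\end{multline}
To prove it, put $d=u-\log(A/A')$ and
\[
\Theta(z)=\sup_d\big\{z(A-A')d-A(e^d-1)-A'(e^{-d}-1)\big\}.
\]
The maximizer solves $Ae^d-A'e^{-d}=z(A-A')$. So $\Theta(1)=\Theta'(1)=0$, and
\[
\Theta''(z)=\frac{(A-A')^2}{\sqrt{z^2(A-A')^2+4AA'}}
\le\frac1{\min\{1,z\}}\,\frac{(A-A')^2}{A+A'} .
\]
Integrating twice from $z=1$ gives \eqref{point}.

Take $z=\alpha(R)/\alpha(r)=(r/R)^a$ and multiply \eqref{point} by $\alpha(r)$.
For fixed $\zeta',\sigma,\sigma'$, integrate against $p_\ep\,d\zeta$. The last
term of \eqref{point} is linear in $(A,A')$, and by \eqref{mix} and the
definition of $u$ its integral vanishes. Integration in the remaining variables
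gives \eqref{upper}.
\end{proof}

\begin{coro}\label{ident}
If a weak solution satisfies \eqref{mom} and \eqref{diss}, then $H(f(t))$ is
absolutely continuous on $[T_0,T_1]$, with derivative $-D(f(t))$.
\end{coro}

\begin{proof}
When $D(f)<\infty$, Fatou's lemma and \eqref{E3} give $D(f^\ep)\to D(f)$, and
\eqref{E1} gives $\cE_\ep(f)\to0$. Both quantities are bounded by $CD(f)$. By
\eqref{lower}, $D_\ep(f)\to D(f)$ in $L^1(T_0,T_1)$. Since $H(f^\ep)\to H(f)$
at each time, we may pass to the limit in \eqref{chain}.
\end{proof}

The next estimate is the main step of the paper.

\begin{prop}\label{comm}
There is $c>0$ such that, for every density with $D(f)<\infty$,
\[
D_\ep(f)-D(f)+c\,\cK_\ep(f)\le
\begin{cases}0,&0<a\le2,\\
C\ep^{-a/2}m(\sqrt\ep)\,J_\ep(f),&2<a<3.\end{cases}
\]
\end{prop}

\begin{proof}
Let $\chi_1,\chi_2\ge0$ be $C^2$ functions which vanish at $0$ and satisfy
\begin{equation}\label{bell}
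\tfrac19(\cL\chi_1)_++\tfrac14(\cL\chi_2-11\chi_2)_+\le1-c .
\end{equation}
We first show that, for even $G\ge0$ and $Y=\log(r/R)$,
\begin{equation}\label{ito}
\EE_R\Big(\cD(M_kG)+(\chi_1+\chi_2)(Y)\,\cH(M_kG)
+c\int_0^{\cT_\ep}\cG(S_tG)\,dt\Big)\le\cD(G).
\end{equation}
If $G$ is smooth and positive, consider
\[
\Phi(t,y)=\cD(S_tG)+\chi_1(y)\cH(S_tG)+\chi_2(y)\cN(S_tG)\ge0 .
\]
By \eqref{flow}, \eqref{nine} and \eqref{bell},
\[
(\partial_t+\cL)\Phi\le-\cG+(\cL\chi_1)\cH+(\cL\chi_2-11\chi_2)\cN\le-c\,\cG,
\]
where all functionals are evaluated at $S_tG$. It\^o's formula, localization
and Fatou's lemma give
\[
\EE_R\Big(\Phi(\cT_\ep,Y_{\cT_\ep})+c\int_0^{\cT_\ep}\cG(S_tG)\,dt\Big)
\le\Phi(0,0)=\cD(G).
\]
For general $G\neq0$, apply this to $S_\delta G$ and let $\delta\to0$, using
$\cD(S_\delta G)\le\cD(G)$ and Fatou's lemma. Now \eqref{ito} follows from
$\cH\le\cN$, \eqref{skew} and Jensen's inequality.

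Let $a\le2$, so that $\chi(ay)\le\chi(2y)$. Choose
\[
\chi_1(y)=e^{-y}-1+y,\qquad\chi_2(y)=\chi(2y)-\chi_1(y).
\]
Then $\cL\chi_1=1$. For $y\ge0$ we have
$\chi_1\le y^2/2\le(\cosh2y-1)/4$. So $\chi_2\ge0$, and
\[
\cL\chi_2-11\chi_2\le\tfrac{29}4-\tfrac{17}4\cosh2y+2\sinh2y
\le\tfrac{29}4-\tfrac{15}4=\tfrac72 .
\]
For $y\le0$ put $w=e^{-y}$. Then $\chi_2=w^2-w-\log w\ge(w-1)^2$, and
\[
\cL\chi_2-11\chi_2\le2w^2+1-11(w-1)^2\le\tfrac{31}9<\tfrac72 .
\]
Hence \eqref{bell} holds with $c=1/72$. We apply \eqref{ito} to $G=F_\zeta$ and
integrate against $\alpha(R)d\zeta$. In view of \eqref{upper}, this proves the
first case.

Let $2<a<3$. Choose $a_1\in(a^2,9)$, $\chi_1=a_1(e^{-y}-1+y)$ and $\chi_2=0$.
Then \eqref{bell} holds with $c=\min\{1/2,1-a_1/9\}$. There is $y_0>0$ such that
$\chi(ay)\le\chi_1(y)$ for $|y|\le y_0$, and we always have $\chi(aY)\le q$.

Suppose first that $R\le\delta_0\sqrt\ep$ with $\delta_0$ small. By Lemma
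\ref{Mk}, \eqref{gap} and \eqref{gauss}, the expectation in \eqref{upper} is at
most $\cD(F_\zeta)/2$. By \eqref{flow},
$\int_0^\infty\cG(S_tF_\zeta)\,dt\le\cD(F_\zeta)$. So this region produces no
error.

For $R>\delta_0\sqrt\ep$ we use \eqref{ito}. By Lemma \ref{Mk} and the Gaussian
tail of $r-R$, the remainder is at most
\[
\EE_R\big(q\,\mathbf 1_{|Y|>y_0}\cH(M_kF_\zeta)\big)
\lesssim\EE_R\big(qk^2\mathbf 1_{|Y|>y_0}\big)\cV(F_\zeta)
\lesssim(\ep/R^2)^2\,\cV(F_\zeta).
\]
We integrate over the shells $R\sim2^j\sqrt\ep$, using \eqref{gap} and
\eqref{Wmod}. The total error is bounded by
\[
C\ep^{-a/2}\sum_{j\ge0}2^{-j(a+4)}m(2^j\sqrt\ep)\,\omega(2^j\sqrt\ep)
\lesssim\ep^{-a/2}m(\sqrt\ep)\,\omega(\sqrt\ep).
\]
We conclude by \eqref{Jmod}.
\end{proof}

By \eqref{chain} and Corollary \ref{ident}, $\frac d{dt}J_\ep=D_\ep-D$. So
Propositions \ref{coer} and \ref{comm} give the following result.

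\begin{theo}\label{lyap}
Let $f$ be a weak solution satisfying \eqref{mom} and \eqref{diss}. Then
$J_\ep=J_\ep(f(t))$ is absolutely continuous on $[T_0,T_1]$. Put $e_\ep=0$ if
$a\le2$, and $e_\ep=C\ep^{-a/2}m(\sqrt\ep)$ if $a>2$. For almost every $t$ we
have $\frac d{dt}J_\ep\le e_\ep J_\ep$ and, for all $0<\lambda\le1$ and
$0<\kappa<1$,
\begin{equation}\label{ode}
\frac d{dt}J_\ep+c\lambda^{-2s}J_\ep\le e_\ep J_\ep
+C_\kappa\,\ep\lambda^{-2s}\big(1+\lambda^{-2}\omega(\lambda)^{1-\kappa}\big).
\end{equation}
\end{theo}

\section{Smoothing effect of $L^p$ weak solutions}\label{s4}

In this section $2s\le a<\min\{3,2+2s\}$.

\begin{theo}\label{Lp}
Let $f$ be a weak solution satisfying \eqref{mom}, and let
$[t_0,t_1]\subset[T_0,T_1]$. If $\sqrt f\in L^\infty([t_0,t_1];H^\eta)$ for all
$\eta<1$, then $f\in L^\infty([t',t_1];\cS)$ for all $t'\in(t_0,t_1)$.
\end{theo}

Fix $p\in(2,3)$ such that
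\begin{equation}\label{p}
a-\min\{2s,1\}<3-3/p ,
\end{equation}
and write $\|g\|_{(p)}=\|g\|_{L^1}+\|g\|_{L^p}$. In this section $r=|v-v_*|$.
For $g,h\in L^1\cap L^2$ and $\varphi\in H^\infty$, the integral
\[
\cQ(g,h,\varphi)=\int d\nu\iint g_*h\,r^{-a}
\big(\overline{\varphi(v')}-\varphi(v)\big)dvdv_*
\]
converges absolutely. It is the weak form of $Q(g,h)$, and
$\la Q(f,f),\varphi\ra=\cQ(f,f,\varphi)$ for a density $f\in L^2$.

\begin{lemm}\label{tri}
If $\hat\varphi$ or $\hat h$ is supported in $\{|\xi|\le\lambda\}$, where
$\lambda\ge1$, then
\[
|\cQ(g,h,\varphi)|\lesssim\lambda^{2s}
\min\{\|g\|_{(p)}\|h\|_{(2)},\,\|g\|_{(2)}\|h\|_{(p)}\}\,\|\varphi\|_{L^2}.
\]
\end{lemm}

\begin{proof}
Write $v=v_*+re$ and $c=\cos(\theta/2)$. Then $v'=v_*+cre'$, where $e'$ runs
over the circle $e'\cdot e=c$. Exchanging $e$ and $e'$, we find
\[
\int r^{-a}h\,\overline{\varphi(v')}\,dv
=c^{a-3}\int r^{-a}\varphi\,\overline{h(v'')}\,dv,
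\qquad v''=v_*+c^{-1}re' .
\]
Let $(\Theta,Z,w)=(\varphi,h,v')$ if $\hat\varphi$ has the stated support, and
$(\Theta,Z,w)=(h,\varphi,v'')$ otherwise. Since $c^{a-3}-1=O(\theta^2)$,
\[
|\cQ(g,h,\varphi)|\lesssim\int d\nu\iint|g_*|r^{-a}|Z|
\Big(|\overline{\Theta(w)}-\Theta(v)|+\theta^2|\Theta|\Big)dvdv_* .
\]
In both cases $|w-v|\lesssim r\theta$ and $|\overline{w-v}|\lesssim r\theta^2$.
Put
\[
\tilde\Theta=|\Theta|+\lambda^{-1}|\nabla\Theta|+\lambda^{-2}|\nabla^2\Theta|,
\qquad w_t=v+t(w-v).
\]
Using Taylor's formula when $\lambda r\theta\le1$, together with
$\lambda r\theta^2\le\theta^2+(\lambda r\theta)^2$, we get
\[
|\overline{\Theta(w)}-\Theta(v)|\lesssim\theta^2\tilde\Theta(v)
+\min\{1,(\lambda r\theta)^2\}\int_{[0,1]}\overline{\tilde\Theta(w_t)}\,\pi(dt).
\]
Here $\pi$ is Lebesgue measure plus unit masses at $0$ and $1$. For fixed $t$
and $\theta$, the vector $w_t-v_*$ makes a fixed angle with $e$, and its length
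is a fixed multiple of $r$, between $r/2$ and $2r$. So we may change variables
from $v$ to $w_t$ as above. Moreover
$\int\min\{1,(\lambda r\theta)^2\}d\nu\lesssim(\lambda r)^{2s}$. By the
Cauchy--Schwarz inequality, whenever $n_1+n_2=2(a-2s)$,
\[
|\cQ|\lesssim\lambda^{2s}
\Big(\iint\frac{|g_*|Z^2}{r^{n_1}}\Big)^{1/2}
\Big(\iint\frac{|g_*|\tilde\Theta^2}{r^{n_2}}\Big)^{1/2}
+\iint\frac{|g_*||Z|\tilde\Theta}{r^a}.
\]
We now use Bernstein's inequalities, and Young's inequality in the form
\[
\iint|g_*||\psi|\,r^{-n}\lesssim\|g\|_{(p_1)}\|\psi\|_{(p_2)},\qquad
0\le n<\min\{3,\,6-3/p_1-3/p_2\}.
\]
Consider the first term. If $g$ is measured in $L^p$, we take
$n_1=n_2=a-2s<3-3/p$. If $g$ is measured in $L^2$, the factor containing
$\varphi$ allows any exponent below $3/2$, and the factor containing $h$ allows
any exponent below $9/2-6/p$. The sum of these two bounds exceeds $2(a-2s)$ by
\eqref{p}. In the second term, Bernstein's inequality lowers the index $3/p'$
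of the space $L^{p'}$ containing $\tilde\Theta$ by $\min\{2s,1\}$, at the cost
of at most $\lambda^{2s}$. The condition in Young's inequality then becomes
\eqref{p}.
\end{proof}

We also use the coercivity estimate of \cite[Proposition 2.1]{AMUXY}. Let $f$
be a density, $0<s'<s\le a/2$, and suppose that $\la v\ra^af$ is bounded in
$L^{3/(3-a+2s')}$. Then, for $h\in\cS$,
\begin{equation}\label{amuxy}
-\cQ(f,h,h)\ge c\|\la v\ra^{-a/2}h\|_{H^s}^2
-C\|\la v\ra^{-a/2}h\|_{H^{s'}}^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{Lp}]
All bounds below are uniform in time. By the Sobolev embedding and \eqref{mom},
$\la v\ra^\ell f$ is bounded in $L^{p_1}$ for all $\ell$ and all $p_1<3$. In
particular \eqref{amuxy} applies for $s'$ close to $s$. Interpolation with
$\|\tau_yf-f\|_{L^1}\lesssim|y|^{1/2}$ gives $\kappa\in(0,s)$ such that
$\|\tau_yf-f\|_{(p)}\lesssim|y|^\kappa$.

Let $f_j=\Delta_jf=\psi_j*f$, $j\ge0$, be the Littlewood--Paley blocks, with
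real even kernels. For $j\ge1$ the spectrum of $f_j$ lies in
$2^{j-1}\le|\xi|\le2^{j+1}$. We have $f_j\in\cS$ and
$\|f_j\|_{(p)}\lesssim2^{-j\kappa}$. Suppose that
\begin{equation}\label{ind}
\|f_j\|_{(2)}\lesssim2^{-j\beta}\qquad\text{on }[t',t_1].
\end{equation}
This is true for $\beta=\kappa$ and $t'=t_0$. We show that \eqref{ind} holds
with $\beta+\kappa/4$ on $[t'',t_1]$ for any $t''>t'$. By induction $f$ is then
bounded in every Sobolev space, and \eqref{mom} gives the theorem.

Let $j$ be large. The function $f_j$ is Lipschitz in time with values in $L^2$,
and
\[
\tfrac12\tfrac d{dt}\|f_j\|_{L^2}^2=\cQ(f,f,\Delta_jf_j)=\cQ(f,f_j,f_j)+R_j .
\]
Put $f^<=\sum_{i\le j-5}f_i$, $f^>=f-f^<$ and $\tilde f_j=\sum_{|i-j|\le2}f_i$.
The form $\cQ$ is invariant under simultaneous translation of its three
arguments. Consequently it vanishes when their spectra are compact and the sum
of the spectra does not contain $0$. For the same reason
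$\cQ(g,h,\Delta_j\varphi)=\int\psi_j(y)\cQ(\tau_yg,\tau_yh,\varphi)\,dy$. Hence
\begin{multline*}
R_j=\int\psi_j(y)\,\cQ(\tau_yf^<-f^<,\tau_y\tilde f_j,f_j)\,dy\\
-\cQ(f^>,f_j,f_j)+\sum_{i\ge0}\cQ(f^>,f_i,\Delta_jf_j).
\end{multline*}
We apply Lemma \ref{tri}. In the first two terms we measure the first argument
in $\|\cdot\|_{(p)}$. In the sum we use $\|f^>\|_{(2)}\lesssim2^{-j\beta}$ and
$\lambda\sim2^{\min\{i,j\}}$. This gives
\[
|R_j|\lesssim2^{j(2s-\kappa-\beta)}\|f_j\|_{L^2}.
\]

By frequency localization,
$\|\la v\ra^{-a/2}f_j\|_{H^s}\gtrsim2^{js}\|\la v\ra^{-a/2}f_j\|_{L^2}$. Also
$\la v\ra^\ell f_j$ is bounded in $L^2$ uniformly in $j$, for every $\ell$. So
\eqref{amuxy} and interpolation give, for every $N$,
\[
-\cQ(f,f_j,f_j)\gtrsim2^{2sj}\|\la v\ra^{-a/2}f_j\|_{L^2}^2
\ge2^{j(2s-\kappa/2)}\|f_j\|_{L^2}^2-C_N2^{-jN}.
\]
Therefore
\[
\tfrac d{dt}\|f_j\|_{L^2}^2+c\,2^{j(2s-\kappa/2)}\|f_j\|_{L^2}^2
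\lesssim2^{j(2s-\kappa/2)}2^{-2j(\beta+\kappa/2)},
\]
and $\|f_j\|_{L^2}\lesssim2^{-j(\beta+\kappa/2)}$ on $[t'',t_1]$. Finally,
\eqref{mom} gives
$\|f_j\|_{L^1}\lesssim2^{j\kappa/4}\|f_j\|_{L^2}+C_N2^{-jN}$. This completes
the induction.
\end{proof}

\section{Smoothing effect of $L^1$ weak solutions}\label{s5}

We use the following consequence of the entropy dissipation estimates of
\cite{ADVW}. It is established, at each fixed time, in the proof of
\cite[Corollary 2.4]{AMUXY}: every density $g$ satisfies
\begin{equation}\label{advw}
\|\la v\ra^{-a/2}\sqrt g\|_{H^s}^2\lesssim1+D(g).
\end{equation}
We begin by reducing part 1) of Theorem \ref{main} to part 2).

\begin{prop}\label{auto}
If $a\le2s$, then \eqref{mom} implies \eqref{diss}.
\end{prop}

\begin{proof}
Let $g=f^\ep$, whose entropy and moments are bounded uniformly in $\ep$ and
$t$. By the fractional Hardy inequality and \eqref{advw},
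\[
\int g(v)|v-v_*|^{-a}dv\le1+\int_{|v-v_*|\le1}g(v)|v-v_*|^{-2s}dv
\lesssim\la v_*\ra^a(1+D(g)).
\]
Split $g_*$ according to whether $g_*\le K$ or $g_*>K$. Then \eqref{E2} gives
\[
\cE_\ep(f)\le C_K+C(1+D(g))\int_{g>K}\la v\ra^ag\,dv .
\]
The last integral is $O((\log K)^{-1/2})$ by the entropy and moment bounds. For
large $K$, \eqref{lower} therefore yields
\[
D_\ep(f)\ge\tfrac12D(f^\ep)-\tfrac12\cE_\ep(f)\ge\tfrac14D(f^\ep)-C .
\]
By \eqref{chain}, $\int_{T_0}^{T_1}D(f^\ep)\,dt$ is bounded independently of
$\ep$. Fatou's lemma gives \eqref{diss}.
\end{proof}

From now on we may assume both \eqref{mom} and \eqref{diss}.

\begin{proof}[Proof of Theorem \ref{main} for $a\le2$]
Let $y=J_\ep/\ep$. By Theorem \ref{lyap}, $y$ is nonincreasing. Since
$\omega\le2$, we also have
$\dot y\le-c\lambda^{-2s}(y-C\lambda^{-2})$ for all $\lambda\in(0,1]$. Choosing
$\lambda^{-2}=y/(2C)$, we obtain
\begin{equation}\label{ricc}
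\dot y\le-c'y^{1+s}\qquad\text{whenever }y\ge2C .
\end{equation}
Thus $y(t)\lesssim1+(t-T_0)^{-1/s}$, whatever the value of $y(T_0)$. Letting
$\ep\to0$ gives \eqref{fisher} and the monotonicity of $I$. In particular
$\sqrt f$ is bounded in $H^1$ for times away from $T_0$. The Schwartz
regularity follows from Theorem \ref{Lp} if $a\ge2s$. If $a<2s$, it follows
from \cite[Theorem 1.2]{AMUXY}, as stated in the introduction, since
\eqref{diss} holds.
\end{proof}

For $a>2$ we have to control $e_\ep$, which we do by induction on the scale.

\begin{lemm}\label{local}
Let $2<a<\min\{3,2+2s\}$ and $a/2-s<\eta<1$. Let $t_0\in[T_0,T_1)$, and suppose
that $J_\ep(f(t_0))\le K\ep^\eta$ for $0<\ep\le1$. Then there is $\tau>0$,
depending on $K$ and $\eta$ but not on $t_0$, such that $f$ is bounded in $\cS$
on compact subsets of $(t_0,t_1]$, where $t_1=\min\{t_0+\tau,T_1\}$.
\end{lemm}

\begin{proof}
Choose $\mu>0$ small, then $\kappa>0$ much smaller, and then $\beta\in(0,s]$,
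such that
\[
\eta+\beta\le\min\big\{1,\ \mu+\eta(1-\mu)(1-\kappa),\
2\eta-a/2+s(1-\mu)\big\}.
\]
This is possible because $a/2-s<\eta<1$. The choice can be made uniformly for
$\eta$ in compact subsets of this interval.

Suppose that, for some $\ep$ and some $X\ge1$,
\begin{equation}\label{hyp}
J_{\ep'}(f(t))\le X\ep'^\eta\qquad
\text{for }\ep\le\ep'\le1,\quad t_0\le t\le t_1 .
\end{equation}
Take $\lambda^2=\ep^{1-\mu}$. By Lemma \ref{mod},
$\omega(\lambda)\lesssim X\lambda^{2\eta}$ and $m(\sqrt\ep)\lesssim X\ep^\eta$.
So \eqref{ode} becomes
\[
\tfrac d{dt}J_\ep+c\lambda^{-2s}J_\ep\le CX^2\lambda^{-2s}\ep^{\eta+\beta}.
\]
Therefore, on $[t_0,t_1]$,
\begin{equation}\label{duh}
J_\ep(f(t))\le e^{-c\lambda^{-2s}(t-t_0)}J_\ep(f(t_0))
+CX^2\ep^{\eta+\beta}\min\{1,\tau\ep^{-s}\}.
\end{equation}
The last term is at most $CX^2\tau^{\beta/s}\ep^\eta$.

Enlarge $K$ so that $K\ge1$ and $J_1(f(t))\le K$ for all $t$. Choose $\tau$
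with $16CK\tau^{\beta/s}\le1$. Suppose that $J_{\ep'}\le2K\ep'^\eta$ on
$[t_0,t_1]$ for $2^{-n}\le\ep'\le1$, which is true for $n=0$. Since $J_\ep$
increases with $\ep$, \eqref{hyp} holds with $X=4K$ for all $\ep\ge2^{-n-1}$.
Then \eqref{duh} gives $J_\ep\le2K\ep^\eta$ for these $\ep$. By induction this
bound holds for all $\ep\in(0,1]$.

Now \eqref{duh} gives $J_\ep\lesssim\ep^{\eta+\beta}$ on $[t',t_1]$ for every
$t'>t_0$. We repeat this last step with larger exponents and later initial
times. It yields $J_\ep\lesssim\ep^{\eta'}$ on $[t',t_1]$ for all $\eta'<1$ and
all $t'>t_0$. By \eqref{Jmod}, the hypothesis of Theorem \ref{Lp} holds on
$[t',t_1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $a>2$]
In case 2) we have $a<4s$. Hence $a<2+2s$, and we can choose
$\eta\in(a/2-s,s)$. By \eqref{diss}, \eqref{advw} and interpolation with
\eqref{mom}, $\sqrt{f(t_0)}\in H^\eta$ for almost every $t_0$. We take such a
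$t_0$ as close to $T_0$ as we wish. In case 3) we take $t_0=T_0$, and we may
assume $\eta<1$. In both cases Lemma \ref{local} applies at $t_0$, by
\eqref{Jmod}.

Let $t^*$ be the supremum of the $t\le T_1$ such that $f$ is bounded in $\cS$
on compact subsets of $(t_0,t]$. On compact subsets of $(t_0,t^*)$ we have
$m(\sqrt\ep)\lesssim\ep^{3/2}\|f\|_{L^\infty}$. So
$e_\ep=O(\ep^{(3-a)/2})$ tends to zero there. Dividing
$\frac d{dt}J_\ep\le e_\ep J_\ep$ by $\ep$ and letting $\ep\to0$, we see that
$I(f(t))$ is nonincreasing on $(t_0,t^*)$. It is finite, because a nonnegative
Schwartz function satisfies
\[
|\nabla f(v)|^2\lesssim f(v)\sup_{|w-v|\le1}\big(f(w)+|\nabla^2f(w)|\big).
\]
Thus $J_\ep(f(t))\le\ep I(f(t))\le K\ep$ with a fixed $K$ as $t\uparrow t^*$.
Lemma \ref{local} can be restarted at such times with a fixed $\tau$. It
follows that $t^*=T_1$ and that $f$ is bounded in $\cS$ up to $T_1$.

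Finally, on $[t',T_1]$ with $t'>T_0$, the term $e_\ep y$ can be absorbed in
\eqref{ricc} once $\ep$ is small. Letting $\ep\to0$ and then $t'\to T_0$ gives
\eqref{fisher}.
\end{proof}

\end{document}
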